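\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title[Weak limits of smooth Euler flows]{Every incompressible motion is a weak limit of smooth solutions to 3D Euler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathbf{f}}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\begin{document}

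\begin{abstract}
We show that every smooth divergence-free vector field on $[0,T]\times\T^3$ with constant momentum is a weak limit of smooth solutions to the unforced incompressible Euler equation with bounded energy. There is no restriction on $T$ or on the size of the field. Statements of this type were known for the rough solutions given by convex integration. The same fields are weak inviscid limits of smooth unforced Navier--Stokes flows. In particular, the large scales of a solution approaching a blow-up can be reproduced by solutions which stay smooth, and which afterwards follow any prescribed motion.
\end{abstract}

\maketitle

\section{Introduction}

We work on the torus $\T^3=\R^3/\Z^3$ with the unforced incompressible Euler equation
\begin{equation}\label{euler}
\dt u+(u\cdot\nabla)u+\nabla P=0,\qquad \Div u=0 .
\end{equation}
A smooth initial value generates a unique smooth solution on a maximal interval $[0,T^*)$. By the recent works \cite{OpenAI} on $\R^3$ (see also \cite{Zheng}) and \cite{ABC} on $\T^3$, the time $T^*$ can be finite. Vasseur and Vishik \cite{VV} proved that every such singular solution is linearly unstable to perturbations of very short wavelength. Their purpose was to understand what a computation with finite resolution can predict about an Euler flow.

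Their theorem concerns infinitesimal perturbations. It leaves open what unresolved scales of finite amplitude can do to the resolved ones. In mathematical terms, one has to find the weak limits of sequences of smooth solutions with bounded energy. This is a form of the closure problem of turbulence (see De Lellis and Sz\'ekelyhidi \cite{DLS}). Two constraints pass to the limit, namely
\begin{equation}\label{motion}
\Div v=0,\qquad \frac{d}{dt}\int_{\T^3}v\,dx=0 .
\end{equation}
We call \emph{incompressible motion} a field $v\in C^\infty([0,T]\times\T^3;\R^3)$ satisfying (\ref{motion}). Our main result is that there is no other constraint on a smooth limit.

\begin{theo}\label{main}
For every $2\leq p<\infty$ there is an integer $s$ with the following property. Let $T>0$ and let $v$ be an incompressible motion on $[0,T]$. Then there are solutions $(u_n,P_n)\in C^\infty([0,T]\times\T^3)$ to (\ref{euler}) such that
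\begin{equation}\label{conv}
\sup_{0\leq t\leq T}\Big(\|u_n(t)-v(t)\|_{H^{-1}}+\|\nabla P_n(t)\|_{L^\infty}\Big)\longrightarrow0,
\end{equation}
\begin{equation}\label{bound}
\sup_n\sup_{0\leq t\leq T}\|u_n(t)\|_{L^p}\leq C .
\end{equation}
The constant $C$ depends only on $p$, $T$, and an upper bound for $\|v\|_{C^s}$. In particular, $u_n(t)\rightharpoonup v(t)$ in $L^p$ for every $t\in[0,T]$.
\end{theo}

Thus any finite number of Fourier modes of a smooth solution can be made to follow those of $v$, with any accuracy. The energy needed depends neither on the number of modes nor on the accuracy. For singular solutions this gives the following.

\begin{cor}\label{cor1}
Let $u$ be a smooth solution to (\ref{euler}) which blows up at $T^*$, and let $0<T_1<T^*<T$. Let $v$ be any incompressible motion on $[0,T]$ with the same momentum as $u$. Then there are solutions $u_n$, smooth on all of $[0,T]$ and with bounded energy, such that $u_n(t)\rightharpoonup u(t)$ for $t\leq T_1$, and $u_n(t)\rightharpoonup v(t)$ for $t\geq T^*$.
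\end{cor}

Next, weak limits satisfy no closed equation at any level of energy, however small.

\begin{cor}\label{cor2}
Let $s$ correspond to $p=2$. For all $T,E_0>0$ there is $\delta>0$ such that every incompressible motion on $[0,T]$ with zero momentum and $\|v\|_{C^s}\leq\delta$ is the limit, in the sense (\ref{conv}), of smooth solutions with $\|u_n(t)\|_{L^2}\leq E_0$.
\end{cor}

Finally, a vanishing viscosity brings no further constraint.

\begin{cor}\label{cor3}
Let $v$ be an incompressible motion on $[0,T]$, and $2\leq p<\infty$. For all small $\nu>0$ there is a smooth solution $u^\nu$ on $[0,T]$ to the unforced Navier--Stokes equation with viscosity $\nu$, such that $u^\nu$ is bounded in $L^\infty(0,T;L^p)$ and converges to $v$ in $C^0([0,T];H^{-1})$ as $\nu\to0$.
\end{cor}

In all these statements the initial values converge only weakly. By the $L^2$ stability of smooth solutions, this is unavoidable unless $v$ itself solves (\ref{euler}). The energy carried by the small scales in our construction is large compared with that of $v$, and we do not determine its least possible value. The theorem is false for $p=\infty$. Indeed, if $u_n$ is uniformly bounded and $\nabla P_n\to0$ uniformly, then
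$$
\hat u_n(t,k)=\int_{\T^3}u_n(0,x)\exp\big(-2\pi i\,k\cdot(x+tu_n(0,x))\big)\,dx+o(1),
$$
which forces the Fourier coefficients of the limit to be analytic in time.

\vskip0.3cm
For weak solutions, results of this kind are known as $h$-principles. Isett and Oh \cite[Theorem A.1]{IO} approximated the smooth compactly supported divergence-free fields on $\R\times\R^3$ which conserve linear and angular momentum by solutions of class $C^{1/5-}$. Daneri and Sz\'ekelyhidi \cite{DS} prescribed the Reynolds stress as well, and the regularity was raised to $C^{1/3-}$ in \cite{BDSV}. Sz\'ekelyhidi and Wiedemann \cite{SW} generated all measure-valued solutions by weak solutions. Buckmaster and Vicol \cite{BV} obtained H\"older continuous Euler flows as inviscid limits of weak solutions to Navier--Stokes which are not required to be of Leray type. These works use convex integration, which adds oscillations at infinitely many scales and does not produce classical solutions.

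Much less is known for smooth solutions. They are determined by their initial values, and for oscillations of amplitude one and wavelength $\eps$ the local theory guarantees only a lifespan which vanishes with $\eps$. DiPerna and Majda \cite{DM} showed, by explicit flows independent of one coordinate, that a weak limit of smooth solutions need not be a solution. Cheverry \cite{Cheverry} constructed strongly oscillating approximate solutions. Enciso, Fern\'andez and Meyer \cite{EFM} approximated analytic vortex sheets by exact solutions, locally in time. To our knowledge, Theorem \ref{main} is the first $h$-principle for classical time-dependent solutions in three dimensions.

\vskip0.3cm
Here is the idea of the proof. We write $v$ as the total flux of many streams of free particles with constant total density, as in the generalized flows of Brenier \cite{Brenier}. A stream with velocity $W$ carries the density wave $\exp(2\pi i(\sigma t+k\cdot x))$ when $\sigma+k\cdot W=0$. If $W$ is large and almost orthogonal to $k$, a small density wave gives a large flux. We put the streams in disjoint straight pipes, repeated with period $\eps$. Without density waves this is a Mikado flow of \cite{DS}, a steady solution with zero pressure. A density wave becomes a travelling swelling of a pipe, which sets the surrounding fluid in motion.

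For the perturbation so created, the Gronwall estimate allows a growth like $\exp(Ct/\eps)$. We therefore do not solve an initial value problem. We solve for the particle displacement on the whole time interval at once, using the coercivity of the action. This way of avoiding growing modes is used in the blow-up constructions \cite{OpenAI,ABC}, and rests on the least action principle \cite{Brenier}. There it corrects waves of small amplitude. Here both the velocity and the relative swelling must stay fixed as $\eps\to0$, so we need estimates which are uniform in $\eps$. We also need arbitrarily fast streams, in order to carry all the time frequencies of $v$.

The main new ingredient is the design of the pipes. Each one consists of many coaxial shells of geometrically increasing speed, separated by layers at rest. A deformation which varies along the pipe loses a fixed fraction of its energy in each shell that is fast compared with it. The thin and fast inner shells are thus shielded, and this gives the uniform estimates.

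\vskip0.3cm
We now state the two steps precisely. Fix an integer $3\times3$ matrix $B$ with characteristic polynomial $X^3-2$. For large integers $K\leq V$, let
$$
A=I+V^{-1}B,\qquad \cE=\{A\ff:\ \ff\in\Z^3\text{ primitive},\ |\ff|\leq2K\},
$$
where we keep only one vector of each pair $\pm\ff$. Note that $k\cdot e\in V^{-1}\Z$ for $k\in\Z^3$ and $e\in\cE$. For $(\sigma,k)\in\Z\times\Z^3$ we always write
$$
\Lambda=1+|\sigma|+|k|.
$$
A \emph{family of streams} is a set of complex numbers $c_e(\sigma,k)$, $e\in\cE$, which vanish when $k\cdot e=0$, and satisfy
\begin{equation}\label{balance}
c_e(-\sigma,-k)=\overline{c_e(\sigma,k)},\qquad \sum_{e\in\cE}c_e(\sigma,k)=0 .
\end{equation}
We put $|c(\sigma,k)|=\sum_e|c_e(\sigma,k)|$. The \emph{flux} of the family is
\begin{equation}\label{flux}
\sum_{\sigma,k,e}c_e(\sigma,k)\,W_e(\sigma,k)\exp\big(2\pi i(\sigma t+k\cdot x)\big),\qquad W_e(\sigma,k)=-\frac{\sigma}{k\cdot e}\,e .
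\end{equation}
In Section \ref{sec2} we represent a given field as such a flux.

\begin{prop}\label{prop1}
There is an absolute integer $C_1$ such that the following holds for $K\geq C_1$ and $V\geq K^{C_1}$. Let $v$ be a smooth real divergence-free field on $\T\times\T^3$, with $\hat v(\sigma,k)=0$ whenever $\sigma=0$ or $k=0$. Then $v$ is the flux of a family of streams such that
$$
|c(\sigma,k)|\leq\begin{cases}K^{C_1}V^{-1}|\hat v(\sigma,k)|&\text{if }\Lambda\leq K,\\ C_1\Lambda\,|\hat v(\sigma,k)|&\text{if }\Lambda>K.\end{cases}
$$
\end{prop}

In Sections \ref{sec3} and \ref{sec4} we realize small families of streams by exact solutions.

\begin{prop}\label{prop2}
For every integer $p\geq2$ there is an integer $C_0$ such that the following holds for $C_0\leq K\leq V\leq2^K$. Let $v$ be the flux of a family of streams with
\begin{equation}\label{small}
K^{C_0}\sum_{\Lambda\leq K}|c(\sigma,k)|+\sum_{\Lambda>K}(V\Lambda)^{C_0}|c(\sigma,k)|\leq1 .
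\end{equation}
Then there are smooth solutions to (\ref{euler}) satisfying (\ref{conv}) and (\ref{bound}), with $T=1/2$ and $C=K^{C_0}V$.
\end{prop}

Let us deduce Theorem \ref{main}. We may assume that $p$ is an integer. By a Galilean transformation and the scaling $u\mapsto\lambda u(\lambda t,x)$, we may also assume that $v$ has zero momentum and that $T=1/2$. Extend $v$ to a smooth $1$-periodic function of $t$, by a linear extension operator acting in $t$ only. Subtract its time average multiplied by a bump of integral one supported in $(1/2,1)$. Proposition \ref{prop1} then applies. Set
$$
C_2=C_0+C_1+2,\qquad V=K^{C_2},\qquad s=(C_2+1)C_0+7 .
$$
If $K\geq\|v\|_{C^s}$, then $|\hat v|\leq C_sK\Lambda^{-s}$, and both terms in (\ref{small}) are at most $C_s'/K$. Proposition \ref{prop2} applies for $K$ large, and proves the theorem.

Corollary \ref{cor1} follows by applying the theorem to $\vartheta(t)u+(1-\vartheta(t))v$, where the cutoff $\vartheta$ equals $1$ on $[0,T_1]$ and is supported in $[0,T^*)$. For Corollary \ref{cor2}, let $C$ be the constant in (\ref{bound}) for $p=2$, the interval $[0,1]$, and the unit ball of $C^s$. Fix $\lambda\leq\min(1/T,E_0/C)$. For $\delta$ small, $\lambda^{-1}v(t/\lambda,x)$ extends from $[0,\lambda T]$ to a motion in this unit ball. We apply the theorem and scale back.

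For Corollary \ref{cor3}, and for later use, we recall a standard stability property. Let $u$ solve (\ref{euler}) on $[0,T]$, and let $\tilde u$ be a smooth solution with viscosity $\nu\geq0$. The energy estimate for $d=\tilde u-u$ reads
\begin{equation}\label{stab}
\frac{d}{dt}\|d\|_{H^4}\leq C\big(\|u\|_{H^5}+\|d\|_{H^4}\big)\|d\|_{H^4}+C\nu\|u\|_{H^6},
\end{equation}
the last term being absent if $\nu=0$. If $\|d(0)\|_{H^4}$ and $\nu$ are small enough, then $\tilde u$ stays close to $u$ in $H^4$, and therefore stays smooth on $[0,T]$ (see \cite{BKM}). Corollary \ref{cor3} follows by taking $u^\nu(0)=u_{n(\nu)}(0)$, where $n(\nu)\to\infty$ slowly enough.

\section{Free streams and prescribed motions}\label{sec2}

\begin{proof}[Proof of Proposition \ref{prop1}]
We treat $\sigma>0$, $k\neq0$, and define the coefficients for $\sigma<0$ by conjugation. Suppose that $e_1,e_2,e_3\in\cE$ form a basis, and that $k\cdot e_i\neq0$ for each $i$. Write $\hat v(\sigma,k)=\sum a_ie_i$ and set
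$$
c_{e_i}(\sigma,k)=-\frac{k\cdot e_i}{\sigma}\,a_i,
$$
the other coefficients being zero. Then $\sum c_{e_i}W_{e_i}=\hat v$ and $\sum c_{e_i}=-k\cdot\hat v/\sigma=0$. It remains to choose the basis.

Let $\Lambda>K$. Consider the three coordinate vectors, together with $(1,1,1)$ and $(1,2,3)$. Any three of them are independent. So at least three of their images under $A$ are not orthogonal to $k$, and for these $|a_i|\leq C|\hat v|$.

Let $\Lambda\leq K$. The plane $k^\perp$ is spanned by two integer vectors of length at most $K$. The linear form $\ff\mapsto k\cdot B\ff$ does not vanish on this plane, since $B^T$ has no rational eigenvalue. Among the two vectors and their sum, two therefore lie outside its kernel. We make them primitive and call them $\ff_1,\ff_2$. Let $\ff_3$ be a coordinate vector with $k\cdot\ff_3\neq0$, and take $e_i=\pm A\ff_i$. Then
$$
0<|k\cdot e_i|\leq CK^2/V\quad(i=1,2),\qquad |k\cdot e_3|\geq1/2 .
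$$
Cramer's rule gives $|a_i|\leq CK^2|\hat v|$. Hence $c_{e_1}$ and $c_{e_2}$ are bounded by $CK^4V^{-1}|\hat v|$, and so is $c_{e_3}=-c_{e_1}-c_{e_2}$.
\end{proof}

\section{Shielded pipes and the linear problem}\label{sec3}

In this section we construct the steady flow, and we invert the linearized Lagrangian equation around it. The parameters are chosen in the following order. First,
$$
L=3(p+5),\qquad S=20L,
$$
and $\beta\in(0,1/p]$ is a constant depending only on $p$, fixed in the proof of Lemma \ref{linear}. Then come $K$, which is large depending on $p$, and $V\in[K,2^K]$. Next, $R\geq V$ is a frequency cutoff. Finally $\eps$ is small depending on all of these. We take $1/\eps$ to be an integer multiple of $\det(VI+B)$, so that
$$
\eps^{-1}\Z^3\subset\Gamma:=A\Z^3 .
$$
The notation $X\lesssim X'$ means $X\leq K^CX'$, with $C$ depending only on $p$. Thus $\log V\lesssim1$, but \emph{powers of $V$ and $R$ are not absorbed in this notation}. We write $C_R$ for constants which may depend on $p,K,V,R$, but not on $\eps$.

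\subsection*{The pipes}
We use the variable $y=x/\eps$. For each $e=A\ff\in\cE$ we choose a line of direction $e$, so that all these lines and their distinct $\Gamma$-translates are at mutual distance larger than $8\rho$, where $\rho=K^{-6}$.

To see that this is possible, we argue before applying $A$. Distinct integer translates of a line of direction $\ff$ are at distance at least $1/|\ff|$. Choose the base points $y_\ff$ one after the other, so that $(y_\ff-y_{\ff'})\cdot(\ff\times\ff')$ is at distance at least $1/(4\#\cE)$ from $\Z$ when $\ff'\neq\ff$. At each step at most half of $\T^3$ is excluded. Since $\#\cE\leq CK^3$, all distances are then at least $K^{-5}/C$.

Near a line $y_0+\R e$ we write
$$
y=y_0+ze+y',\qquad y'\perp e,\qquad r=|y'|,\qquad \partial_e=e\cdot\nabla,
$$
and we call \emph{pipe} the set $r<2\rho$. Let $J=\lceil\beta^{-1}\log_2(V/\eps)\rceil$ and
$$
M_j=\frac V\eps\,2^{\beta(j-J)},\qquad \lambda_j=\max\big(1,2^{\beta(j-J)}\big).
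$$
Note that $1/2\leq M_0\leq1$. Let $J'$ be the first index with $\lambda_{J'}\geq R$. We define radii $r_j$ and thicknesses $h_j=r_j-r_{j+1}$ by $r_0=\rho$ and
$$
h_j=\frac{c_*\rho}{(1+\min(j,J-j))^2}\quad(j<J),\qquad r_j=\frac\rho2\,\lambda_j^{-p}\quad(j\geq J).
$$
Here $c_*\in[1/8,1/2]$ is determined by $r_J=\rho/2$. We have $r_j\leq2r_{j+1}$ for all $j$. For $0\leq j\leq J'$, the \emph{shell} $j$ is the set $r_{j+1}\leq r<r_j$. The set $r<r_{J'+1}$ is the \emph{core}.

In the pipe of direction $e$, each $(\sigma,k)$ with $\Lambda\leq R$ and $k\cdot e\neq0$ is assigned to one shell:
\begin{itemize}
\item if $\Lambda\leq K$, to the first $j$ with $\eps M_j|k\cdot e|\geq K$;
\item if $\Lambda>K$, to the first $j$ with $\lambda_j\geq\Lambda$.
\end{itemize}
Since $|k\cdot e|\geq1/V$, in both cases $j\leq J'$ and $|\sigma|\leq\eps M_j|k\cdot e|$. In the first case $\lambda_j\leq2K$ and $2^{\beta(J-j)}\leq4KV$. In the second $\lambda_j\leq2\Lambda$. It follows that, for the assigned shell,
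\begin{equation}\label{assigned}
h_j^{-1}\lesssim\Lambda^p,\qquad \eps M_j|k\cdot e|\lesssim\begin{cases}1&\text{if }\Lambda\leq K,\\ V\Lambda^2&\text{if }\Lambda>K.\end{cases}
\end{equation}
At most $C(K\lambda_j)^4$ pairs are assigned to the shell $j$.

We now choose a smooth profile $w(r)$ in each pipe. It vanishes in the core and for $r\geq\rho$. Divide the shell $j$ into four layers of equal thickness, and let $w$ vanish near their boundaries. Going inward:
\begin{itemize}
\item in the first layer, $w=0$;
\item in the second, $w$ is a bump equal to $M_j$ on an interval of length $h_j/8$;
\item in the third, $w$ consists of disjoint bumps of equal width, one for each assigned pair $\pm(\sigma,k)$, and this bump equals $-\sigma/(\eps k\cdot e)$ on its middle half;
\item in the fourth, $w$ is a bump which makes $\int w\,r\,dr$ vanish over the shell.
\end{itemize}
On the shell $j$ we then have
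\begin{equation}\label{dw}
|\partial_y^\alpha w|\leq C_\alpha M_j\big((K\lambda_j)^4/h_j\big)^{|\alpha|},
\end{equation}
where $C_\alpha$ depends only on $\alpha$. Let $b=w(r)e$ in the pipes, and $b=0$ elsewhere. This field is smooth and $\Gamma$-periodic, has zero mean, and satisfies $\Div b=0$ and $(b\cdot\nabla)b=0$.

For each assigned pair we also fix a smooth function $\psi_{e,\sigma,k}(r)=\psi_{e,-\sigma,-k}(r)\geq0$. It is supported inside the middle half of the corresponding bump, and has mean one on $\R^3/\Gamma$. By (\ref{assigned}), we can take its derivatives up to order $S$ to be $\lesssim\Lambda^C$.

\subsection*{The function spaces}
To avoid working on a torus of size $1/\eps$, we treat all the translates $v(t,\tau+\cdot)$ at once. We consider functions of $(t,\tau,y)\in\T\times\T^3\times\R^3$ such that
$$
F(t,\tau,y+y_1)=F(t,\tau+\eps y_1,y)\qquad\text{for }y_1\in\Gamma .
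$$
These are the functions on a flat seven-dimensional torus $\cQ$ of volume close to one, on which the Sobolev inequalities hold uniformly in $\eps$. Their restrictions to $\tau=0$ are $\eps^{-1}\Z^3$-periodic in $y$. Their frequencies in $y$ lie in $\eps k+\Gamma^*\subset\eps\Z^3$, where $k$ is the frequency in $\tau$ and $\Gamma^*$ is the dual lattice. The operators $\nabla$ and $\Div$ act in $y$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(\cQ)$.

Fix a smooth $1$-periodic function $0\leq\mu(t)\leq1$, equal to $0$ on $[0,1/2]$ and to $1$ on $[5/8,7/8]$. Set
$$
D=\dt+b\cdot\nabla,\qquad \cL=-D^2+\mu,\qquad \fa(X,X')=\langle DX,DX'\rangle+\langle\mu X,X'\rangle .
$$
The term $\mu$ will modify the Euler equation only outside $[0,1/2]$. Let $E$ be the space of vector fields with $\|X\|_E^2=\|X\|^2+\|DX\|^2<\infty$. The Poincar\'e inequality along the lines $t\mapsto(t,\tau,y+tb(y))$, $0\leq t\leq1$, gives
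\begin{equation}\label{coercive}
\|X\|_E^2\leq C\,\fa(X,X)
\end{equation}
with an absolute constant. In a pipe, $D$ commutes with multiplication by any function of $r$, even a discontinuous one.

Let $\cG$ be the finite-dimensional space spanned by the functions
$$
\chi_{e,\sigma,k}=\psi_{e,\sigma,k}(r)\exp\Big(2\pi i\big(\sigma t+k\cdot\tau+\eps k\cdot(y-y')\big)\Big),
$$
and let $\Pi$ be the orthogonal projection on $\cG$. These functions are the density waves. They are mutually orthogonal and satisfy
\begin{equation}\label{transported}
D\chi_{e,\sigma,k}=0 .
\end{equation}
The space $\cG$ is invariant under translations in $(t,\tau)$, and $\|\gamma\|_{C^S}\leq C_R\|\gamma\|$ for $\gamma\in\cG$.

We define a weight $M$, nonincreasing in $r$. It equals $M_j$ on the shell $j$, $M_{J'+1}$ in the core, $M_0(2-r/\rho)$ for $\rho\leq r\leq2\rho$, and zero outside the pipes. Note that $M\leq4VR/\eps$. Let $Z=(\dt,\nabla_\tau)$. To the derivative
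\begin{equation}\label{cD}
\cD=\partial_e^nZ^a\partial_y^\alpha\qquad\text{we give the order}\qquad 3n+|a|+L|\alpha| .
\end{equation}
For $n\geq1$ it is defined only in the pipes. With the convention $M^0=1$ on all of $\cQ$, our norm is
$$
N(\eta)=\sum_{\cD\text{ of order}\,\leq S}\|M^n\cD\eta\|_E .
$$

In a pipe, a function on $\cQ$ has a Fourier expansion
$$
\sum_{\sigma,k,\ell}F_{\sigma,k,\ell}(y')\exp\big(2\pi i(\sigma t+k\cdot\tau+\kappa z)\big),\qquad \kappa=\ell+\eps k\cdot e,\quad\ell\in\Z .
$$
The symbol of $\partial_e$ is $2\pi i\kappa$, and that of $D$ is $2\pi i(\sigma+w\kappa)$. Note that
\begin{equation}\label{kappa}
\kappa\in\frac\eps V\,\Z,\qquad\text{and}\qquad |\kappa|\leq\eps|k\cdot e|\ \text{ whenever }|\kappa|<1/2 .
\end{equation}
We write $\Omega=M|\kappa|$ and $\Omega_j=M_j|\kappa|$. The thicknesses were chosen for the sake of the next lemma.

\begin{lemm}\label{symbol}
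Let $\kappa\neq0$. Then
\begin{equation}\label{thick}
h_j^{-1}\lesssim\big(1+|\log\Omega_j|+\log\Lambda\big)^2\quad(j<J),\qquad \lambda_j\leq\Omega_j\quad(j\geq J).
\end{equation}
Moreover $|w\kappa|\leq C\Omega$, and for $1\leq|\alpha|\leq S$,
\begin{equation}\label{dwk}
|\kappa\,\partial_y^\alpha w|\lesssim(\Lambda+\Omega)^{(p+5)|\alpha|} .
\end{equation}
\end{lemm}

\begin{proof}
Let $j<J$. If $|\kappa|\geq1/2$, then $2^{\beta j}\leq4\Omega_j$. If $|\kappa|<1/2$, then (\ref{kappa}) gives $2^{\beta(J-j)}\leq V|k\cdot e|/\Omega_j$. Since $\log V\lesssim1$, the first inequality follows. The second follows from $|\kappa|\geq\eps/V$.

Now use (\ref{dw}). For $j<J$, the left side of (\ref{dwk}) is
$$
\lesssim\Omega_j\big(1+|\log\Omega_j|+\log\Lambda\big)^{2|\alpha|}\lesssim(\Lambda+\Omega_j)^2 .
$$
For $j\geq J$ it is $\lesssim\Omega_j\lambda_j^{(p+4)|\alpha|}\leq\Omega_j^{1+(p+4)|\alpha|}$.
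\end{proof}

We call \emph{operator of order $d$} a sum of boundedly many terms $\cP Z^a\partial_y^\alpha$, possibly multiplied by derivatives of $\mu$, with $3n+|a|+L|\alpha|\leq d$. Here $\cP$ is either the identity (and $n=0$), or a Fourier multiplier in the pipes whose symbol depends on $(y',\sigma,k,\ell)$ and is $\lesssim(\Lambda+\Omega)^n$. By Lemma \ref{symbol}, $D$ has order $3$, and
$$
T_\alpha=(\partial_y^\alpha w)\,\partial_e\qquad(\alpha\neq0)
$$
has order $L|\alpha|$. The operators $D$, $M$, $\partial_e$ and $T_\alpha$ commute with each other.

\begin{lemm}\label{embed}
Let $\cT$ be an operator of order $d$. If $d\leq S$, then $\|\cT\eta\|\lesssim N(\eta)$, and this bound uses only terms of $N$ whose index $\alpha$ occurs in $\cT$. If $d\leq S-4L$, then $\|\cT\eta\|_{L^\infty}\lesssim N(\eta)$.
\end{lemm}

\begin{proof}
The first statement follows from Parseval's identity and $(\Lambda+\Omega)^n\lesssim\Lambda^n+\Omega^n$. The second is the Sobolev inequality on $\cQ$ when $\cP$ is the identity.

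Otherwise let $\xi=Z^a\partial_y^\alpha\eta$, and fix a point $y'$ and a mode $(\sigma,k,\ell)$. Suppose $\kappa\neq0$. Let $U$ be the disc $r<r_j$ if $y'$ is in the shell $j$ (with $j=J'+1$ for the core), and the disc $r\leq|y'|$ if $|y'|\geq\rho$. On $U$ we have $M\geq M(y')$. By (\ref{thick}), the inverse of the radius of $U$ is $\lesssim(1+\Omega(y'))^p$. The two-dimensional Sobolev inequality on $U$ therefore gives
$$
(\Lambda+\Omega(y'))^n|\xi_{\sigma,k,\ell}(y')|\lesssim\sum_{|\alpha'|\leq2}\big\|(\Lambda+\Omega)^{n+p}\partial_{y'}^{\alpha'}\xi_{\sigma,k,\ell}\big\|_{L^2(r<2\rho)} .
$$
For $\kappa=0$ the same bound follows from the Sobolev inequality on the whole disc. We sum over the modes by Cauchy--Schwarz, using $\sum\Lambda^{-6}(1+|\kappa|)^{-2}\leq C$, and we count the factor $|\kappa|$ as one more derivative in $y$. In total, the order has increased by at most $3(p+3)+3L\leq4L$.
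\end{proof}

\subsection*{The linear estimate}
Let $f$ be a smooth vector field and $G$ a smooth function on $\cQ$. For $\cD$ as in (\ref{cD}), consider the smooth decompositions
\begin{equation}\label{decomp}
\cD f=DF_1+F_0+\nabla\phi,\qquad \cD G=\Div H,
\end{equation}
on $\cQ$ if $n=0$, and on the pipes if $n\geq1$. We set
$$
[f,G]=\sum_{|\alpha|\leq18}\|\partial_y^\alpha f\|+\sum_{\cD\text{ of order}\,\leq S}\inf\big\|M^n(F_0,F_1,\phi,H,DH)\big\|,
$$
where the infimum is over all decompositions (\ref{decomp}). The following lemma is the heart of the proof.

\begin{lemm}\label{linear}
If $[f,G]<\infty$, there are smooth $\eta,q$ on $\cQ$ and $\gamma\in\cG$, depending linearly on $(f,G)$ and real when $f$ and $G$ are real, such that
\begin{equation}\label{lin}
\cL\eta-\nabla q=f,\qquad \Div\eta=G+\gamma,\qquad \gamma=\eps\,\Pi q,
\end{equation}
and
$$
N(\eta)+\eps^{-1/2}\|\gamma\|\lesssim[f,G].
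$$
\end{lemm}

The unknown $\gamma$ is a small correction of the density waves. The shells cannot screen a pressure gradient directed along the pipe, and the last equation in (\ref{lin}) serves to make this gradient small.

\begin{proof}
Let $E_\cG=\{X\in E:\Div X\in\cG\}$, and write $G=\Div H_0$ with $H_0$ smooth. By (\ref{coercive}) and the Lax--Milgram lemma, there is a unique $\eta\in H_0+E_\cG$ such that, with $\gamma=\Div\eta-G$,
$$
\fa(\eta,X)+\eps^{-1}\langle\gamma,\Div X\rangle=\langle f,X\rangle\qquad\text{for all }X\in E_\cG .
$$
The distribution $\cL\eta-f$ vanishes on divergence-free fields. By Fourier series on $\cQ$, it is a gradient $\nabla q$. The frequencies in $y$ of the elements of $\cG$ are nonzero, so each of these elements is the divergence of a smooth field. This gives $\gamma=\eps\Pi q$.

We prove the estimate assuming that the solution is smooth, and we justify this in Step 5. Order the terms of $N(\eta)$ lexicographically by $(|\alpha|,n,|a|)$. Fix $\cD$ of order at most $S$, and a decomposition (\ref{decomp}) of size at most $2[f,G]$. Let $\zeta=\cD\eta$.

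By the Leibniz rule, $[\cD,\cL]\eta$ is a combination of terms
\begin{equation}\label{comm}
DT_{\alpha'}\cD'\eta,\qquad T_{\alpha'}T_{\alpha''}\cD''\eta,\qquad \mu^{(l)}\cD'''\eta .
\end{equation}
Here $\alpha',\alpha'',l$ are nonzero, and $\cD'$, $\cD''$, $\cD'''$ are obtained from $\cD$ by removing $\partial_y^{\alpha'}$, $\partial_y^{\alpha'+\alpha''}$, $\dt^l$ respectively. We include the first type of term in $DF_1$, and the others in $F_0$. Then
\begin{equation}\label{diff}
\cL\zeta-\nabla(\cD q+\phi)=DF_1+F_0,\qquad \Div(\zeta-H)=\cD\gamma .
\end{equation}
Let $\Theta$ be the sum of $[f,G]$ and of the terms of $N(\eta)$ which precede $\cD$. By Lemma \ref{embed},
$$
\|M^n(F_0,F_1,\phi,H,DH)\|\lesssim\Theta .
$$
Let $N_*=N(\eta)+[f,G]$. We will show that
\begin{equation}\label{goal}
\|M^n\zeta\|_E\lesssim\Theta+C_R\,\eps^{1/2}N_* .
\end{equation}
By induction this gives $N(\eta)\lesssim[f,G]+C_R\eps^{1/2}N_*$, and the last term is absorbed for $\eps$ small.

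\vskip0.2cm
\noindent\emph{Step 1: the case $n=0$.}
If $\alpha=0$, we test (\ref{diff}) with $\zeta-H$. Since $\Pi$ commutes with $Z$, we have $\langle Z^aq,Z^a\gamma\rangle=\eps^{-1}\|Z^a\gamma\|^2$. So (\ref{coercive}) gives $\|\zeta\|_E+\eps^{-1/2}\|Z^a\gamma\|\lesssim\Theta$. In particular,
\begin{equation}\label{gamma}
\|\gamma\|\lesssim\eps^{1/2}[f,G].
\end{equation}
If $\alpha\neq0$, then $\cD\gamma=\Div H'$, where the only nonzero component of $H'$ is a derivative of $\gamma$. We have $DH'=0$ and $\|H'\|\leq C_R\|\gamma\|$. Testing with the divergence-free field $\zeta-H-H'$ gives (\ref{goal}).

\vskip0.2cm
From now on $n\geq1$. We work in one pipe. The coefficients of (\ref{diff}) depend only on $(t,y')$, so we may fix $(k,\ell)$, with $\kappa\neq0$, and add the squares of the estimates at the end. We write $\xi_r$ for the radial component of a field $\xi$.

\vskip0.2cm
\noindent\emph{Step 2: the outer part of the pipe.}
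Let $M_*=\min(M,M_0)$, a Lipschitz function with $|M_*'|\leq1/\rho$. Set
$$
\omega=\big(M_*-|\kappa|^{-1}\big)_+,\qquad \omega_1=|\kappa|^{-1}M_*^{n-1}\mathbf 1_{\{\omega>0\}}\leq M_*^n .
$$
If $\omega\not\equiv0$, then $|\kappa|>1$. So $\gamma$ has no component on this mode, and $\xi=\zeta-H$ is divergence free. So is
$$
X=\omega^{2n}\xi-\frac{(\omega^{2n})'}{2\pi i\kappa}\,\xi_r\,e .
$$
We have $|(\omega^{2n})'|/|\kappa|\lesssim\omega^n\omega_1$. Testing (\ref{diff}) with $X$ and using (\ref{coercive}), we get
$$
\|\omega^n\xi\|_E\lesssim\|M^n(F_0,F_1,H,DH)\|+\|\omega_1\xi\|_E .
$$
For every $\kappa\neq0$ we have $M_*^n\lesssim\omega^n+|\kappa|^{-1}M_*^{n-1}$. Therefore
$$
\|M_*^n\zeta\|_E\lesssim\|M^n(F_0,F_1,H,DH)\|+|\kappa|^{-1}\|M^{n-1}\zeta\|_E .
$$
The last term corresponds to $\cD$ with $n$ replaced by $n-1$. After summing over the modes,
\begin{equation}\label{outer}
\|M_*^n\zeta\|_E\lesssim\Theta .
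\end{equation}

\vskip0.2cm
\noindent\emph{Step 3: reduction to slow divergence-free fields.}
Call the mode $(k,\ell)$ \emph{short} if $|\kappa|\geq1/2$, and \emph{long} otherwise. For $0\leq j\leq J'$, let $d_j=|e|/h_j$ in the short case, and $d_j=r_j/h_j$ in the long case. Let $\Pi_j$ be the projection on the time frequencies $\sigma$ such that
\begin{equation}\label{slow}
2d_j(1+|\sigma|)\leq\Omega_j,\qquad\text{and, in the long case,}\quad \ell=0\ \text{ and }\ \Lambda\leq R .
\end{equation}
We first check that
\begin{equation}\label{rejected}
\Omega_j\lesssim\Lambda^3\qquad\text{whenever (\ref{slow}) fails.}
\end{equation}
If the second condition fails, then $\Lambda>R$, because a long mode with $\ell\neq0$ has $|k\cdot e|\geq1/(2\eps)$. By (\ref{kappa}), $\Omega_j\lesssim VR\Lambda\leq\Lambda^3$. Suppose that the first condition fails, and that $\Omega_j\geq1$. It is enough to see that $d_j\lesssim(\Lambda\Omega_j)^{1/2}$. For $j<J$ this follows from (\ref{thick}). For $j\geq J$, we have $d_j\lesssim1$ in the long case, while $d_j\lesssim R^p$ and $\Omega_j\geq1/\eps$ in the short case. This proves (\ref{rejected}).

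Let $\|\cdot\|_j$ be the $L^2$ norm on $\{r<r_j\}$, and set
$$
I_j=\|(\zeta,D\zeta)\|_j^2,\qquad \cR_j=\|(F_0,F_1,\phi,H,DH)\|_j+\|(1-\Pi_j)(\zeta,D\zeta)\|_j+\varrho .
$$
Here $\varrho=C_R\,\eps^{n+1/2}N_*$, with $C_R$ large enough, for the finitely many modes with $\ell=0$ and $|k|\leq R$. For all other modes $\varrho=0$. In the rest of this step and in the next one, $C$ is an absolute constant.

We claim that there is a divergence-free field $\xi=\Pi_j\xi$ on $\{r<r_j\}$, orthogonal to $e$ in the long case, such that
\begin{equation}\label{approx}
\|(\zeta-\xi,\,D\zeta-D\xi)\|_j\leq C\cR_j .
\end{equation}
In the short case we take $\xi=\Pi_j(\zeta-H)$. If $\Pi_j=0$ we take $\xi=0$. There remains the case $\ell=0$, $|k|\leq R$. Then $|\kappa|\leq C_R\eps$. By Lemma \ref{symbol}, on the range of $\Pi_j$ the symbol of $D$ and its derivatives in $y$ are bounded by $C_R$.

We first estimate the pressure. Let $\Lambda\leq R$. By $\Pi q=\gamma/\eps$ and (\ref{gamma}),
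$$
\Big|\int q_{\sigma,k,0}\,\psi_{e,\sigma,k}\,dy'\Big|\leq C_R\,\eps^{-1/2}N_* .
$$
By the first equation in (\ref{lin}), $\nabla_{y'}q_{\sigma,k,0}$ is bounded in $H^{18}(r<\rho)$ by $C_RN_*$. The Poincar\'e inequality thus bounds $q_{\sigma,k,0}$ in $H^{19}(r<\rho)$ by $C_R\eps^{-1/2}N_*$. Since $n\geq1$, we have $|\alpha|\leq19$. Each $\partial_e$ contributes a factor $C_R\eps$, so
\begin{equation}\label{tiny}
\|\Pi_j\partial_e\cD q\|_j+\|\Pi_j\cD\gamma\|_j+\|\Pi_j\partial_e\zeta\|_j\leq C_R\,\eps^{n+1/2}N_* .
\end{equation}

Let $X$ be the component of $\Pi_j\zeta$ parallel to $e$, multiplied by $\mathbf 1_{\{r<r_j\}}$, and test (\ref{diff}) with $X$. The pressure enters only through $\Pi_j\partial_e(\cD q+\phi)$. By (\ref{tiny}) its norm is at most $\varrho+C_R\eps\|\phi\|_j\leq\cR_j$. So (\ref{coercive}) gives $\|X\|_E\leq C\cR_j$.

Let $\xi'$ be the component of $\Pi_j(\zeta-H)$ orthogonal to $e$. By (\ref{diff}) and (\ref{tiny}),
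$$
\|\Div\xi'\|_j\leq C_R\big(\eps^{n+1/2}N_*+\eps\|H\|_j\big).
$$
Integrating $\Div\xi'$ in one coordinate of the disc, we find a field $H'\perp e$ with $\Div H'=\Div\xi'$ and $\|(H',DH')\|_j\leq C_R\|\Div\xi'\|_j\leq\cR_j$. Then $\xi=\xi'-H'$ satisfies (\ref{approx}).

\vskip0.2cm
\noindent\emph{Step 4: attenuation across a shell.}
By (\ref{diff}) and (\ref{approx}), every divergence-free $X\in E$ supported in $\{r<r_j\}$ satisfies
\begin{equation}\label{almost}
|\fa(\xi,X)|\leq C\cR_j\|X\|_E .
\end{equation}
We construct $X$ by truncating $\xi$ inside the shell $j$. Let $\Sigma$ be the integral of $|\xi|^2+|D\xi|^2$ over this shell. In the second layer $w=M_j$ on an interval of length $h_j/8$, and there $|\sigma+w\kappa|\geq\Omega_j/2$ by (\ref{slow}). So this interval contains a radius $r_*$ with
\begin{equation}\label{trace}
\Omega_j^2\,h_j\int_{r=r_*}|\xi|^2\leq C\Sigma .
\end{equation}
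Take a cutoff $\vartheta(r)$ which goes from $1$ to $0$ inside the first layer, with $|\vartheta'|\leq C/h_j$. Set $X=\xi$ for $r<r_*$, and
$$
X=\vartheta(r)\,\frac{r_*}{r}\,\xi_r|_{r=r_*}\,\frac{y'}{r}+X'\qquad\text{for }r>r_* .
$$
The normal component is continuous at $r_*$, and the first term has divergence $\vartheta'(r_*/r)\,\xi_r|_{r=r_*}$. We choose $X'$ tangent to the cylinders $r=\mathrm{const}$ so as to cancel it. The nonzero angular harmonics are cancelled by an azimuthal field, found by integrating in the angle. The angular mean is zero in the long case, since $\xi$ is then divergence free on each disc. In the short case it is cancelled by a multiple of $e$, found by dividing by $2\pi i\kappa$. In both cases
$$
\|X'\|^2\leq Cd_j^2\,h_j\int_{r=r_*}|\xi|^2,
$$
and this holds for each time frequency separately.

On the support of $X'$ we have $w=0$, so $D=\dt$ there, and $d_j(1+|\sigma|)\leq\Omega_j$. On the whole shell, $1+|\sigma+w\kappa|\leq C\Omega_j$. By (\ref{trace}), it follows that
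$$
\int_{r>r_*}|X|^2+|DX|^2\leq C\Sigma .
$$
We insert $X$ in (\ref{almost}) and apply (\ref{coercive}) to $\xi\mathbf 1_{\{r<r_*\}}$. This gives $\|(\xi,D\xi)\|_{j+1}^2\leq C\Sigma+C\cR_j^2$. By (\ref{approx}),
$$
I_{j+1}\leq C(I_j-I_{j+1})+C\cR_j^2 .
$$
As in the hole-filling argument of Widman \cite{Widman}, we deduce
$$
I_{j+1}\leq\theta I_j+\cR_j^2,\qquad \theta=\frac{C}{C+1}<1 .
$$
The constant $\theta$ is absolute. \emph{We fix $\beta$ so that $2^{2\beta S}\theta<1$.} Multiplying by $M_{j+1}^{2n}$ and summing, we obtain
$$
\int_{r<\rho}M^{2n}\big(|\zeta|^2+|D\zeta|^2\big)\leq\sum_{j\leq J'+1}M_j^{2n}I_j\lesssim I_0+\sum_{j\leq J'}M_j^{2n}\cR_j^2 .
$$

We now sum over the modes and the pipes. The terms $I_0$, and the region $r\geq\rho$, are controlled by (\ref{outer}). We treat the three parts of $\cR_j$ in turn, using that $M_j$ is a geometric sequence.

At a point of radius $r$, the sum of $M_j^{2n}$ over the indices with $r<r_j$ is $\lesssim M^{2n}$. So the first part contributes $\lesssim\Theta^2$.

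For a given $\sigma$, by (\ref{rejected}), the sum of $M_j^{2n}$ over the indices for which (\ref{slow}) fails is $\lesssim(\Lambda^3/|\kappa|)^{2n}$. So the second part contributes
$$
\lesssim\|\Lambda^{3n}Z^a\partial_y^\alpha\eta\|_E^2\lesssim\Theta^2 .
$$
Indeed, the terms of $N$ involved have order at most $S$, the same $\alpha$, and no $\partial_e$.

Finally $M\leq C_R/\eps$, so the third part contributes at most $C_R\,\eps N_*^2$. This proves (\ref{goal}).

\vskip0.2cm
\noindent\emph{Step 5: smoothness.}
Here the constants may depend on $\eps$, and we use the decompositions $F_0=\cD f$, $H=\cD H_0$ at all orders. By Friedrichs' lemma, smooth divergence-free fields are dense among the divergence-free elements of $E$. So (\ref{diff}) can be tested with the latter as soon as $\zeta\in E$ and $F_0,F_1\in L^2$.

Translations in $(t,\tau)$ preserve $D$ and $E_\cG$. Difference quotients in these variables therefore give $Z^a\eta\in E$ for all $a$. Suppose that $Z^a\partial_y^\alpha\eta\in E$ for all $a$ and $|\alpha|\leq l$. Suppose also that, for $|\alpha|<l$, all the $\partial_e$-derivatives of these fields belong to $E$ locally in $\{r<2\rho\}$. Step 2 involves one axial frequency at a time, so it uses no further regularity. By induction on $n$ and $|a|$, it extends the second property to $|\alpha|=l$. The commutator of $\cL$ with a difference quotient in $y$ has the form (\ref{comm}), and involves only $\partial_e$-derivatives near the support of $w$. So Step 1 applies to such quotients, and extends the first property to $|\alpha|=l+1$. Hence $\eta$ is smooth, and $q$ can be taken smooth as well.
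\end{proof}

\section{Swelling pipes and exact solutions}\label{sec4}

We now turn to Proposition \ref{prop2}. The prescribed swelling of the pipes is the real function
$$
g=\sum_{\Lambda\leq R}\sum_ec_e(\sigma,k)\,\chi_{e,\sigma,k}\in\cG .
$$
We look for a displacement $\eta$, a pressure $q$, and $\gamma\in\cG$ such that
\begin{equation}\label{nonlin}
(I+\nabla\eta)^T\cL\eta=\nabla q,\qquad \det(I+\nabla\eta)=1+g+\gamma .
\end{equation}
Write $\det(I+\nabla\eta)=1+\Div\eta+\cJ_2(\eta,\eta)+\cJ_3(\eta,\eta,\eta)$, where $\cJ_2$ is the sum of the principal $2\times2$ minors and $\cJ_3$ is the determinant. Both are viewed as multilinear forms in the components of $\eta$. Then (\ref{nonlin}) is given by the first two equations of (\ref{lin}), with
\begin{equation}\label{rhs}
f=f(\eta,\eta),\qquad G=g-\cJ_2(\eta,\eta)-\cJ_3(\eta,\eta,\eta),
\end{equation}
where $f(\eta,\xi)=-\sum_i(\cL\xi_i)\nabla\eta_i$. We need two lemmas. The first shows that the nonlinear terms lose no derivative in our norm, as is familiar for the Lagrangian formulation in Sobolev spaces \cite{EM}.

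\begin{lemm}\label{product}
For smooth $\eta,\xi,\xi'$,
$$
[f(\eta,\xi),0]+[0,\cJ_2(\eta,\xi)]\lesssim N(\eta)N(\xi),\qquad [0,\cJ_3(\eta,\xi,\xi')]\lesssim N(\eta)N(\xi)N(\xi').
$$
\end{lemm}

\begin{proof}
For $|\alpha|\leq18$, each term of $\partial_y^\alpha f(\eta,\xi)$ is a product of two factors of orders at most $19L$ and $10L$. Lemma \ref{embed} bounds it in $L^2$.

Let $\cD$ have order at most $S$. By the Leibniz rule, $\cD f(\eta,\xi)$ is a combination of terms $(\cD_2\cL\xi_i)\nabla\cD_1\eta_i$. The orders of $\cD_1$ and $\cD_2$ add up to that of $\cD$, and the weight splits accordingly as $M^n=M^{n_1}M^{n_2}$.

If $\cD_2$ has order at most $S/2$, we write the term as
$$
\nabla\big(\cD_1\eta_i\;\cD_2\cL\xi_i\big)-\cD_1\eta_i\,\nabla\cD_2\cL\xi_i ,
$$
which is of the form $\nabla\phi+F_0$. The operators $M^{n_2}\cD_2\cL$ and $M^{n_2}\nabla\cD_2\cL$ have order at most $S/2+L+6\leq S-4L$. So we bound the factor containing $\xi$ in $L^\infty$, and $M^{n_1}\cD_1\eta$ in $L^2$.

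Otherwise $\cD_1$ has order at most $S/2$. By (\ref{comm}), $\cD_2\cL\xi_i=DF_1'+F_0'$ with $\|M^{n_2}(F_0',F_1')\|\lesssim N(\xi)$. We write the term as
$$
D\big(F_1'\,\nabla\cD_1\eta_i\big)+F_0'\,\nabla\cD_1\eta_i-F_1'\,D\nabla\cD_1\eta_i ,
$$
and we bound the factors containing $\eta$ in $L^\infty$.

Finally, $\cD\cJ_2$ and $\cD\cJ_3$ are combinations of Jacobians
$$
\det(\nabla a_1,\nabla a_2,\nabla a_3)=\Div\big(a_1\nabla a_2\times\nabla a_3\big).
$$
Each $a_i$ is a component of one of the arguments, with a derivative $\cD_i$ applied to it. In the case of $\cJ_2$, one of the $a_i$ is instead a coordinate function. By antisymmetry, we may take for $a_1$ the component carrying the highest order. The other components then carry orders at most $S/2$. For $H=a_1\nabla a_2\times\nabla a_3$, we bound $M^n(H,DH)$ by putting $a_1$ and $Da_1$ in $L^2$, and the remaining factors in $L^\infty$.
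\end{proof}

The second lemma is the place where the balance condition (\ref{balance}) is used. Because of it, the fluid displaced by one pipe is absorbed by the neighboring ones.

\begin{lemm}\label{source}
There is a constant $C$, depending only on $p$, such that
$$
[0,g]\lesssim\sum_{\Lambda\leq K}|c(\sigma,k)|+\sum_{\Lambda>K}(V\Lambda)^C|c(\sigma,k)| .
$$
\end{lemm}

\begin{proof}
Since $[0,\Div H]\lesssim N(H)$, it is enough to write $\sum_ec_e\chi_{e,\sigma,k}$ as a divergence, for one fixed $(\sigma,k)$ with $k\neq0$, and to estimate $N$ of the field.

We first push the swelling out of the pipes. Let $\tilde\psi_e(r)$ be a bump of mean one supported in $3\rho<r<4\rho$. Define $\tilde\chi_e$ like $\chi_{e,\sigma,k}$, with $\tilde\psi_e$ in place of $\psi_{e,\sigma,k}$. Then $\chi_{e,\sigma,k}-\tilde\chi_e=\Div H_e$, where $H_e$ is their common exponential factor multiplied by
$$
\frac{y'}{r^2}\int_0^r(\psi_{e,\sigma,k}-\tilde\psi_e)(r')\,r'\,dr' .
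$$
Let $j$ be the shell assigned to $(\sigma,k)$. The field $H_e$ consists of the single mode $(\sigma,k,0)$, and it is supported in $r_{j+1}\leq r\leq4\rho$. There $\Omega\leq\eps M_j|k\cdot e|$. By (\ref{assigned}), $N(H_e)\lesssim1$ if $\Lambda\leq K$, and $N(H_e)\lesssim(V\Lambda)^C$ otherwise.

It remains to treat
$$
\tilde g=\sum_ec_e\tilde\chi_e=g_0(y)\exp\big(2\pi i(\sigma t+k\cdot\tau+\eps k\cdot y)\big),
$$
where $g_0=\sum_ec_e\tilde\psi_e\exp(-2\pi i\eps k\cdot y')$ is $\Gamma$-periodic. By (\ref{balance}), the mean of $g_0$ is at most $C\eps|k|\,|c(\sigma,k)|$. This mean is the coefficient of $\tilde g$ at the frequency $\eps k$ in $y$, and all the other frequencies have length at least $1/2$. Hence $\tilde H=\nabla\Delta^{-1}\tilde g$, and its derivatives in $y$ up to order $S$, are $\lesssim|c(\sigma,k)|$.

In each cylinder $r<3\rho$ the field $\tilde H$ is divergence free. The homotopy formula for the linear retraction on the axis gives $\tilde H=\curl\tilde A$ there, with the same bounds. The formula commutes with translations along the axis, so $\tilde A$ is defined on the corresponding part of $\cQ$. In each cylinder we subtract $\curl(\vartheta\tilde A)$ from $\tilde H$, where $\vartheta(r)$ equals $1$ for $r\leq2\rho$ and is supported in $r<3\rho$. The resulting field still has divergence $\tilde g$, and it vanishes in all the pipes. On its support $M=0$ and $D=\dt$. Its norm $N$ is therefore $\lesssim\Lambda^{S+1}|c(\sigma,k)|$.
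\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Fix $R\geq V$ and take $\eps$ small. Start from $\eta^0=0$. Let $(\eta^{i+1},q^{i+1},\gamma^{i+1})$ be the solution given by Lemma \ref{linear} for the data (\ref{rhs}) evaluated at $\eta^i$. By Lemmas \ref{linear} and \ref{product}, as long as the iterates satisfy $N\leq1$,
\begin{align*}
N(\eta^{i+1})&\lesssim[0,g]+N(\eta^i)^2,\\
N(\eta^{i+1}-\eta^i)+\eps^{-1/2}\|\gamma^{i+1}-\gamma^i\|&\lesssim\big(N(\eta^i)+N(\eta^{i-1})\big)\,N(\eta^i-\eta^{i-1}).
\end{align*}
By Lemma \ref{source} and (\ref{small}), $[0,g]\leq K^{C-C_0}$, with $C$ depending only on $p$. If $C_0$ is large enough, the iteration is therefore a contraction. By Lemma \ref{embed}, $\eta^i$ converges in $C^6(\cQ)$. The limit solves (\ref{nonlin}) and satisfies, at every point,
\begin{equation}\label{pointwise}
|\eta|+|\nabla\eta|+|D\eta|+|D^2\eta|\leq\frac12,\qquad |\gamma|\leq C_R\,\eps^{1/2}.
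\end{equation}

We now restrict to $\tau=0$ and $0\leq t\leq1/2$. Then $\mu=0$, and $\eta$ is $\eps^{-1}\Z^3$-periodic in $y$. So is $q$, which is the limit of the $q^i$ normalized to have zero mean in $y$. By (\ref{pointwise}), $\Psi(t,y)=y+\eta(t,y)$ is a diffeomorphism for each $t$. We define $u$ and $P$ on $[0,1/2]\times\T^3$ by
$$
u(t,\eps\Psi(t,y))=\eps\,(b+D\eta)(t,y),\qquad P(t,\eps\Psi(t,y))=\eps^2q(t,y).
$$
The trajectories of $u$ are the curves $t\mapsto\eps\Psi(t,y+tb(y))$. Since $Db=0$, their acceleration is $\eps D^2\eta$. By the first equation in (\ref{nonlin}), this acceleration equals $-\nabla P$. So the momentum equation holds, and $|\nabla P|\leq\eps$.

The map $y\mapsto y+tb(y)$ preserves volume. By (\ref{transported}), $D\det\nabla\Psi=D(g+\gamma)=0$. The Jacobian of the flow of $u$ is therefore constant along each trajectory, which means that $\Div u=0$. Thus $u$ is a $C^5$ solution to (\ref{euler}).

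On the shell $j$ we have $|\eps b|\lesssim V\lambda_j$. Changing variables and using (\ref{pointwise}),
$$
\|u(t)\|_{L^p}^p\lesssim V^p\Big(1+\sum_{j\geq J}\lambda_j^p\,r_j^2\Big)\lesssim V^p .
$$
This bound is uniform in $\eps$ and $R$.

Let $\Phi\in C^\infty(\T^3)$. With $y$ ranging over $[0,1/\eps]^3$,
\begin{align*}
\int_{\T^3}u\,\Phi\,dx&=\eps^3\int(\eps b+\eps D\eta)\,\Phi(\eps y+\eps\eta)\,(1+g+\gamma)\,dy\\
&=\eps^3\int\eps b\,(1+g)\,\Phi(\eps y)\,dy+O\big(C_R\,\eps^{1/2}\|\Phi\|_{C^1}\big).
\end{align*}
On the support of $\psi_{e,\sigma,k}$ we have $\eps b=W_e(\sigma,k)$. So, with $x=\eps y$ and up to an error $O(C_R\eps)$, the function $\eps b\,(1+g)$ equals
$$
\eps b(y)+\sum_{\Lambda\leq R}\sum_ec_e(\sigma,k)\,W_e(\sigma,k)\,\psi_{e,\sigma,k}(y)\exp\big(2\pi i(\sigma t+k\cdot x)\big).
$$
The functions $\eps b$ and $\psi_{e,\sigma,k}$ are $\Gamma$-periodic and bounded by $C_R$. Their means are $0$ and $1$ respectively. Averaging over the cells of $\eps\Gamma$, we find that $\int u\,\Phi\to\int v_R\,\Phi$ as $\eps\to0$, uniformly in $t$. Here $v_R$ is the part of the series (\ref{flux}) with $\Lambda\leq R$. Since $u$ is bounded in $L^2$, it converges to $v_R$ in $C^0([0,1/2];H^{-1})$. By (\ref{small}), $v_R\to v$ uniformly as $R\to\infty$. Taking $R_n\to\infty$, and then $\eps_n$ small enough, we obtain $C^5$ solutions satisfying (\ref{conv}) and (\ref{bound}).

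Finally, we mollify the initial value of each of these solutions. By (\ref{stab}) with $\nu=0$, this gives $C^\infty$ solutions on $[0,1/2]$ which are as close to it as we wish in $C^0([0,1/2];H^4)$. The velocities and the pressure gradients are then uniformly close, so (\ref{conv}) and (\ref{bound}) are preserved.
\end{proof}

\end{document}
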